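\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cT{\mathcal{T}}
\def\cZ{\mathcal{Z}}
\def\qsym{{\sf QSymm}}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\eps{\varepsilon}
\def\lra{\longrightarrow}

\begin{document}

\title[The algebra of function field multiple zeta values]
{Function field multiple zeta values from a quasisymmetric point of view}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thakur's multiple zeta values span a graded algebra over $\F_q(\theta)$
whose dimensions are known. We determine its multiplicative structure: it is
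a polynomial algebra on $\zeta(q-1)$ and an explicit family of series indexed
by powers of Lyndon words. This determines all algebraic relations among these
values. We also show that deconcatenation of indices makes the quotient by
$\zeta(q-1)$ a cofree Hopf algebra. Together, these results prove a function
field analogue of Goncharov's conjecture on the algebra of multiple zeta
values. They hold for alternating multiple zeta values as well. The method
comes from Baker and Richter's proof that the quasisymmetric functions are
polynomial modulo a prime.
\end{abstract}

\maketitle

\section*{Introduction}

We start with a short account of multiple zeta values over function fields.
A fuller one can be found in~\cite{T1}.

Fix a power $q$ of a prime $p$, and put $K=\F_q(\theta)$ and
$K_\infty=\F_q((1/\theta))$. Let $S_d(s)$ be the sum of $a^{-s}$ over the
monic polynomials $a\in\F_q[\theta]$ of degree $d$. Throughout, $E$ is
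either the trivial group or $\F_q^\times$, and $N$ is its order. For positive
integers $s_i$ and elements $\eps_i\in E$ we set
\[
\zeta\bigl((\eps_1,s_1),\ldots,(\eps_r,s_r)\bigr)=
\sum_{d_1>\ldots>d_r\geq0}
\eps_1^{d_1}S_{d_1}(s_1)\cdots\eps_r^{d_r}S_{d_r}(s_r)\in K_\infty .
\]
For trivial $E$ these are Thakur's \emph{multiple zeta values}, written
$\zeta(s_1,\ldots,s_r)$. For $E=\F_q^\times$ they are Harada's
\emph{alternating} ones~\cite{Ha}. The \emph{weight} is $s_1+\ldots+s_r$.
Let $\cZ_n$ be the $K$-span of the values of weight $n$, with $\cZ_0=K$.
Then $\cZ=\sum_n\cZ_n$ is an algebra~\cite{T3,Ha}. The element
\[
\varpi=\zeta(q-1)
\]
plays the part of $\pi^2$.

For the real multiple zeta values, Goncharov~\cite{Go} conjectured that the
corresponding algebra is graded by weight and is the tensor product of
$\Q[\pi^2]$ with a commutative Hopf algebra whose graded dual is free
associative. In particular, it should be a polynomial algebra.
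Brown~\cite{Br} proved the motivic version, while the statement about real
numbers is open.

Over function fields the linear part of the theory is complete. The weight
is a grading~\cite{Ch,Ha}. The dimensions of the $\cZ_n$, conjectured by
Todd~\cite{To} for trivial $E$, were bounded above by Ngo Dac~\cite{ND}.
They were determined by Chang, Chen and Mishiba~\cite{CCM} and by Im, Kim,
Le, Ngo Dac and Pham~\cite{I1}, who also treated the alternating case.
Algebraic relations are understood for special families, such as the single
zeta values~\cite{CY} and certain values with distinct indices~\cite{M1}.
Hopf algebra structures have been constructed on formal algebras of indices,
before the $K$-linear relations are imposed~\cite{I2}, and
Mishiba~\cite{M2} has found an involution of the quotient by $\varpi$.
To our knowledge, the structure of the algebra $\cZ$ has remained open.
We prove that it is polynomial and that it has the form
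\[
\cZ\cong K[\varpi]\otimes\overline{\cZ},\qquad
\overline{\cZ}=\cZ/\varpi\cZ,
\]
where $\overline{\cZ}$ is a Hopf algebra with free associative dual.

Our approach is taken from Baker and Richter~\cite{BR}, who identify the
algebra $\qsym$ of quasisymmetric functions with the cohomology of
$\Omega\Sigma\mathbb{C}P^\infty$. By Borel's theorem, the reduction of this
Hopf algebra modulo $p$ can fail to be polynomial only through truncation.
They exclude truncation using the James splitting. This provides a basis of
words on which the $p$th power acts letter by letter:
\[
[a_1,\ldots,a_r]^p=[pa_1,\ldots,pa_r].
\]
For trivial $E$, the algebra $\cZ$ is a quotient of $\qsym\otimes K$, but the
bases of~\cite{CCM,I1} are not closed under $p$th powers. The new step here is
to find a basis of words which is. For this we allow letters in two
variables instead of one.

\bigskip

Part 1 treats $\cZ$ as an algebra. Section~\ref{sec:model} introduces the
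two-variable model, and Section~\ref{sec:basis} constructs the basis.
In Section~\ref{sec:poly} we prove that $\cZ$ is polynomial, with explicit
generators (Theorem~\ref{thm:poly}), and we compute the transcendence degree
of the values up to any given weight.

\medskip

Part 2 draws further consequences from the model. The Hopf algebra
$\overline{\cZ}$ and its coaction on $\cZ$ are the subject of
Section~\ref{sec:hopf}. In Section~\ref{sec:odd} we exhibit algebraically
independent families which consist of multiple zeta values themselves and
contain the families of~\cite{CY,M1}.

\part{The multiplicative structure of $\cZ$}

\section{A model by words in two variables}\label{sec:model}

For $d\geq0$ we put
\[
x_d=\prod_{i=1}^d\frac1{\theta-\theta^{q^i}},\qquad
y_d=\sum_{0\leq j<d}x_j^{q-1},\qquad c=\theta-\theta^q .
\]
Thus $x_0=1$ and $y_0=0$. In $K_\infty$ the $x_d$ tend to zero and the $y_d$
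converge. The second identity below is the relation of Thakur~\cite{T2}
on which~\cite{To,ND} are built.

\begin{lem}\label{lem:xy}
For all $d\geq0$,
\[
c\,y_d=x_d^{q-1}\bigl(\theta^q-\theta^{q^{d+1}}\bigr),\qquad
c\,x_{d+1}y_{d+1}=x_d^q .
\]
\end{lem}
\begin{proof}
The first identity holds for $d=0$. If it holds for $d$, then adding
$cx_d^{q-1}$ gives
\[
c\,y_{d+1}=x_d^{q-1}\bigl(\theta-\theta^{q^{d+1}}\bigr).
\]
Now $\theta-\theta^{q^{d+1}}=x_d/x_{d+1}$. The right hand side therefore equals
$x_d^q/x_{d+1}$, which is the second identity. It also equals
$x_{d+1}^{q-1}(\theta-\theta^{q^{d+1}})^q$, which is the first identity
for $d+1$.
\end{proof}

Let $R=K[E][x,y]$ be the polynomial ring over the group algebra of $E$. We
write $e_\eps$ for the basis elements of $K[E]$. Give $e_\eps$, $x$ and $y$
the weights $0$, $1$ and $q-1$. For $f\in R$, let $f(d)\in K$ be the result
of substituting $\eps^d$, $x_d$ and $y_d$ for $e_\eps$, $x$ and $y$.
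The elements of the ideal $R_+=xR$ are our \emph{letters}. For a letter $f$,
the sequence $f(d)$ tends to zero.

We write elements of $R_+^{\otimes r}$ as words $[f_1,\ldots,f_r]$ of
\emph{length} $r$. Juxtaposition of words denotes concatenation, and $u^m$ is
the concatenation of $m$ copies of $u$. The space
$T(R_+)=\bigoplus_{r\geq0}R_+^{\otimes r}$ is a commutative Hopf algebra.
Its coproduct is deconcatenation, and its product is the overlapping shuffle
\[
[f]u*[g]v=[f]\bigl(u*[g]v\bigr)+[g]\bigl([f]u*v\bigr)+[fg](u*v),
\]
with the empty word as unit; see~\cite{Ho}. The words in the letters $x^a$
span a copy of $\qsym\otimes K$.

Let $Y$ be a variable of weight $q-1$, and put $\cH=K[Y]\otimes T(R_+)$.
We define a $K$-linear map $I\colon\cH\lra K_\infty$ by
\[
I\bigl(Y^k[f_1,\ldots,f_r]\bigr)=
\varpi^k\sum_{d_1>\ldots>d_r\geq0}f_1(d_1)\cdots f_r(d_r).
\]
The series converges, and $I$ is a homomorphism of algebras by the usual
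rule for multiplying nested sums.

The next lemma is a form of the interpolation of power sums by Anderson and
Thakur~\cite{AT}.

\begin{lem}\label{lem:P}
For each $n\geq1$ there is a letter $P_n\in xK[x,y]$ of weight $n$ such that
$P_n(d)=S_d(n)$ for all $d$. For $n\leq q$ we may take $P_n=x^n$.
\end{lem}
\begin{proof}
Put $D_i=\prod_{j=0}^{i-1}(\theta^{q^i}-\theta^{q^j})$. Carlitz's
formula~\cite[\S2.5]{T1} states that
\[
\prod_{a\text{ monic},\ \deg a=d}(a-z)
=D_d\Bigl(1-\sum_{i=0}^d x_{d-i}^{q^i}\,z^{q^i}/D_i\Bigr).
\]
Taking logarithmic derivatives gives
\begin{equation}\label{eqn:carlitz}
\sum_{n\geq1}S_d(n)z^{n-1}
=x_d\Bigl(1-\sum_{i\geq0}x_{d-i}^{q^i}\,z^{q^i}/D_i\Bigr)^{-1},
\end{equation}
where $x_j=0$ for $j<0$. For all $d,i\geq0$ we have
\[
x_{d-i}^{q^i}=x_d^{q^i}\prod_{j=1}^i\bigl(\theta^{q^i}-\theta^{q^{d+j}}\bigr).
\]
By Lemma~\ref{lem:xy}, $\theta^{q^{d+1}}=\theta^q-cy_d/x_d^{q-1}$. So the
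product over $j$ is a polynomial of degree $(q^i-1)/(q-1)$ in $y_d/x_d^{q-1}$,
with coefficients independent of $d$. Hence $x_{d-i}^{q^i}$ is the value at
$d$ of an element of $xK[x,y]$ of weight $q^i$. Both assertions follow by
expanding~\eqref{eqn:carlitz}.
\end{proof}

In particular, $\varpi=\sum_d x_d^{q-1}$ is the limit of the $y_d$, and
\begin{equation}\label{eqn:zeta}
\zeta\bigl((\eps_1,s_1),\ldots,(\eps_r,s_r)\bigr)
=I[e_{\eps_1}P_{s_1},\ldots,e_{\eps_r}P_{s_r}].
\end{equation}

\section{A basis closed under $p$th powers}\label{sec:basis}

The following known results are the only input from transcendence theory
that we need. The dimension formula is usually stated as a recursion.

\begin{thm}\label{thm:known}
\begin{enumerate}
\item[(a)] \textup{(\cite{Ch} for trivial $E$, \cite{Ha} for $E=\F_q^\times$.)}
The sum $\sum_n\cZ_n$ is direct.
\item[(b)] \textup{(\cite{CCM,I1} for trivial $E$, \cite{I1} for $E=\F_q^\times$.)}
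We have
\[
\sum_{n\geq0}\dim_K\cZ_n\,t^n=\frac{1-t^q}{1-N(t+\ldots+t^{q-1})-t^q}.
\]
\end{enumerate}
\end{thm}

\begin{defn}\label{defn:A}
The alphabet $\cA$ consists of the monomials $e_\eps x^ay^b$ with $\eps\in E$
and $0\leq b<a$, except for the monomials $x^a$ with $(q-1)\mid a$.
\end{defn}

Thus a monomial is excluded only when $\eps=1$, $b=0$ and $(q-1)\mid a$.
Note that $f\in\cA$ implies $f^p\in\cA$.

\begin{thm}\label{thm:basis}
The map $I$ sends the weight $n$ part of $\cH$ onto $\cZ_n$. The elements
$\varpi^kI(w)$, where $k\geq0$ and $w$ is a word in $\cA$, form a $K$-basis
of $\cZ$.
\end{thm}

We first show, by summation by parts, that these elements span the image of
$I$. We then count them.

\subsection{Summation by parts}

Let $\cT\subseteq R$ be the span of the monomials $e_\eps x^iy^j$ with
$j\geq i\geq1$ and the monomials $y^j$ with $j\geq1$. Define a linear map
$T\mapsto T^+$ from $\cT$ to $R$ by
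\begin{equation}\label{eqn:shift}
(e_\eps x^iy^j)^+=\eps\,c^{-i}\,e_\eps\,x^{qi}(y+x^{q-1})^{j-i}.
\end{equation}
This includes the case $i=0$, $\eps=1$. The map preserves weights, and
Lemma~\ref{lem:xy} shows that
\[
T^+(d)=T(d+1),\qquad T(0)=0 .
\]
The difference $\nabla T=T^+-T$ lies in $R_+$. Define $T_\infty\in K[Y]$,
linearly in $T$, by $(y^j)_\infty=Y^j$ and $(e_\eps x^iy^j)_\infty=0$ for
$i\geq1$. Then $T(d)$ tends to $I(T_\infty)$.

For a word $u$, let $u\triangleleft T$ be $u$ with its last letter multiplied
by $T$. If $u$ is empty, we put $u\triangleleft T=T_\infty$. For a word $v$,
let $T^+\triangleright v$ be $v$ with its first letter multiplied by $T^+$.
If $v$ is empty, we put $T^+\triangleright v=0$. Set
\[
\rho(u,T,v)=u[\nabla T]v-(u\triangleleft T)v+u(T^+\triangleright v)\in\cH,
\]
and let $J$ be the $K[Y]$-span of all these elements.

\begin{lem}\label{lem:parts}
We have $I(J)=0$.
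\end{lem}
\begin{proof}
In the series for $I(u[\nabla T]v)$, let $d'$ and $d''$ be the indices
belonging to the last letter of $u$ and the first letter of $v$. The sum over
the index between them is
\[
\sum_{d'>d>d''}\bigl(T(d+1)-T(d)\bigr)=T(d')-T^+(d'').
\]
If $u$ is empty, the first term on the right is replaced by $I(T_\infty)$.
If $v$ is empty, the second is replaced by $T(0)=0$. Hence
$I(\rho(u,T,v))=0$.
\end{proof}

\begin{lem}\label{lem:letters}
We have $R_+=K\cA+\nabla\cT$.
\end{lem}
\begin{proof}
Let $W$ be the span of all $e_\eps x^ay^b$ with $0\leq b<a$. A monomial
$f=e_\eps x^ay^b$ with $b\geq a\geq1$ lies in $\cT$, so $f\equiv f^+$ modulo
$\nabla\cT$. By~\eqref{eqn:shift}, $f^+$ has smaller degree in $y$ than $f$.
Repeating this step shows that $f$ is congruent to an element of $W$ of the
same weight. If $\eps=1$, the coefficients of this element lie in
$c^{-1}\F_p[c^{-1}]$, because each step contributes a positive power of
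$c^{-1}$.

It remains to treat $x^n$ for $n=k(q-1)$. Apply the preceding reduction to
\[
\nabla(y^k)=x^n+\sum_{b=1}^{k-1}\binom kb x^{(k-b)(q-1)}y^b .
\]
We obtain an element of $W\cap\nabla\cT$ of weight $n$ in which the
coefficient of $x^n$ lies in $1+c^{-1}\F_p[c^{-1}]$. This coefficient is not
zero, since $c$ is transcendental over $\F_p$. All other monomials occurring
in this element belong to $\cA$. Therefore $x^n\in K\cA+\nabla\cT$.
\end{proof}

Let $\cH_{\leq r}$ be the $K[Y]$-span of the words of length at most $r$.
The last two terms of $\rho(u,T,v)$ are shorter than the first. So a word of
length $r$ with a letter in $\nabla\cT$ lies in $J+\cH_{\leq r-1}$. By
Lemma~\ref{lem:letters} and induction on $r$, we obtain
\begin{equation}\label{eqn:span}
\cH_{\leq r}\subseteq J+\sum_wK[Y]\,w ,
\end{equation}
where $w$ runs through the words in $\cA$ of length at most $r$. This
reduction preserves weights.

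\subsection{Counting words}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
A monomial $x^ay^b$ with $b<a$ can be written uniquely as $x^i(xy)^b$ with
$i\geq1$, and $xy$ has weight $q$. The generating function of $\cA$ by weight
is therefore
\begin{equation}\label{eqn:g}
g(t)=\frac{Nt}{(1-t)(1-t^q)}-\frac{t^{q-1}}{1-t^{q-1}} .
\end{equation}
The generating function of the elements $Y^kw$, for words $w$ in $\cA$, is
the inverse of
\[
(1-t^{q-1})\bigl(1-g(t)\bigr)=1-\frac{N(t+\ldots+t^{q-1})}{1-t^q}.
\]
By Theorem~\ref{thm:known}(b), exactly $\dim_K\cZ_n$ of them have weight $n$.

By~\eqref{eqn:span} and Lemma~\ref{lem:parts}, their images span the image
under $I$ of the weight $n$ part of $\cH$. This image contains $\cZ_n$,
by~\eqref{eqn:zeta}. So it equals $\cZ_n$, and the spanning set is a basis.
Theorem~\ref{thm:known}(a) allows us to combine the bases for all $n$.
\end{proof}

Let $F_r=I(\cH_{\leq r})$ and $F_{-1}=0$. This is a multiplicative filtration
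of $\cZ$. Put $V=R_+/\nabla\cT$.

\begin{cor}\label{cor:gr}
The kernel of $I$ is $J$, and $\cA$ is a basis of $V$. The map $I$ induces an
isomorphism of algebras
\[
K[Y]\otimes T(V)\cong\bigoplus_{r\geq0}F_r/F_{r-1},
\]
where $T(V)$ carries the ordinary shuffle product.
\end{cor}
\begin{proof}
The assertion about the kernel follows from~\eqref{eqn:span} and
Theorem~\ref{thm:basis}. These also show that the words in $\cA$ of length $r$
give a $K[Y]$-basis of $F_r/F_{r-1}$. The map
$K[Y]\otimes V^{\otimes r}\lra F_r/F_{r-1}$ is well defined, and these words
span its source by Lemma~\ref{lem:letters}. So the map is bijective, and the
case $r=1$ shows that $\cA$ is a basis of $V$. Finally, the overlapping
shuffle agrees with the shuffle up to shorter words.
\end{proof}

\section{A proof that $\cZ$ is polynomial}\label{sec:poly}

Every element of $\cA$ is uniquely of the form $f^{p^j}$, where
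$f=e_\eps x^ay^b\in\cA$ and $p\nmid\gcd(a,b)$. Choose any total order on these
$f$, and order $\cA$ lexicographically by the pairs $(f,j)$. Words are
compared lexicographically. A non-empty word is \emph{Lyndon} if it is smaller
than each of its non-empty proper right factors.

\begin{thm}\label{thm:poly}
The algebra $\cZ$ is a polynomial algebra over $K$. It is freely generated by
$\zeta(q-1)$ and the elements
\[
I\bigl(u^{p^k}\bigr),\qquad k\geq0,
\]
where $u$ runs through the Lyndon words in $\cA$ which contain a letter
$e_\eps x^ay^b$ with $p\nmid\gcd(a,b)$.
\end{thm}

The associated graded algebra in Corollary~\ref{cor:gr} is far from
polynomial, since $p$th powers vanish in the positive part of a shuffle
algebra. In $\cZ$ itself, the $p$th power acts letter by letter and takes
each generator of the shuffle algebra to another one. This removes the
truncations. The resulting recipe for generators is the one used by
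Hazewinkel~\cite{Hz} for $\qsym$ at a prime. We give the argument in a form
that also serves in Section~\ref{sec:odd}.

\subsection{An auxiliary result on Lyndon words}

Let $\cC$ be a set of homogeneous letters whose classes in $V$ are linearly
independent. Suppose that there is an injective map
$\varphi\colon\cC\lra\cC$ which multiplies weights by $p$ and satisfies
$\varphi(f)(d)=f(d)^p$ for all $d$. We then call $\cC$ a \emph{Frobenius
alphabet}.

Each element of $\cC$ is uniquely of the form $\varphi^j(f)$ with
$f\notin\varphi(\cC)$. As above, we order $\cC$ lexicographically by $(f,j)$,
starting from any total order on the $f$. Then $\varphi$ preserves the order.
Applying it letter by letter, we see that a word $w$ is Lyndon if and only if
$\varphi(w)$ is, and that
\begin{equation}\label{eqn:frob}
I(\varphi(w))=I(w)^p .
\end{equation}
A word is \emph{reduced} if one of its letters lies outside $\varphi(\cC)$.

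\begin{prop}\label{prop:lyndon}
Let $\cC$ be a Frobenius alphabet. Then $\varpi$ and the elements
$I(u^{p^k})$, for $k\geq0$ and reduced Lyndon words $u$ in $\cC$, are
algebraically independent over $K$. If $\cC$ spans $V$, they generate $\cZ$.
\end{prop}
\begin{proof}
Every word $w$ is uniquely a weakly decreasing concatenation of Lyndon words.
Let $m_u(w)$ be the number of factors equal to $u$. We use the following fact,
which goes back to Radford~\cite{Ra}; see~\cite[Theorem~6.2.2]{GR}. The
largest word in the shuffle product of $w'$ and $w''$ is the word $w$ with
$m_u(w)=m_u(w')+m_u(w'')$ for all $u$, and its coefficient is
\[
\prod_u\binom{m_u(w)}{m_u(w')}.
\]
Replacing $w'$ by a smaller word of the same length makes each of its shuffles
with $w''$ smaller. So the fact can be applied repeatedly to longer products.

Let $w$ be a word in $\cC$ of length $r$. Write
$m_u(w)=\sum_kn_{u,k}p^k$ with $0\leq n_{u,k}<p$, and put
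\[
M_w=\prod_{u,k}I\bigl(u^{p^k}\bigr)^{n_{u,k}}\in F_r .
\]
Here $u$ runs through all Lyndon words. By Corollary~\ref{cor:gr}, the class of
$M_w$ in $F_r/F_{r-1}$ is a linear combination of $w$ and smaller
rearrangements of $w$. The coefficient of $w$ is
\[
\prod_u\frac{m_u(w)!}{\prod_k(p^k!)^{n_{u,k}}},
\]
which is prime to $p$ by Legendre's formula. As $\cC$ is linearly independent
in $V$, the $M_w$ are linearly independent over $K[\varpi]$. If $\cC$ spans
$V$, induction on $r$ shows that they form a $K[\varpi]$-basis of $\cZ$.

Each Lyndon word is uniquely of the form $\varphi^j(u)$ with $u$ a reduced
Lyndon word. By~\eqref{eqn:frob},
\[
M_w=\prod_{u\text{ reduced},\ k\geq0}I\bigl(u^{p^k}\bigr)^{N_{u,k}},
\qquad N_{u,k}=\sum_{j\geq0}n_{\varphi^j(u),k}\,p^j .
\]
By uniqueness of expansions in base $p$, every finitely supported family of
exponents $N_{u,k}\geq0$ occurs for exactly one $w$. Thus the $M_w$ are
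precisely the monomials in the proposed generators $I(u^{p^k})$. Finally,
$\varpi$ is transcendental over $K$ by Theorem~\ref{thm:basis}.
\end{proof}

By Corollary~\ref{cor:gr}, $\cA$ is a Frobenius alphabet which spans $V$,
with $\varphi(f)=f^p$. So Theorem~\ref{thm:poly} is a special case of the
Proposition.

\subsection{Algebraic relations and transcendence degrees}

The proofs of Lemma~\ref{lem:P}, of~\eqref{eqn:span} and of
Proposition~\ref{prop:lyndon} are algorithms. They express any multiple zeta
value as a polynomial in the generators. An algebraic relation among multiple
zeta values holds if and only if it holds identically for these polynomials.
This is also true for relations over an algebraic closure $\overline K$,
since algebraic independence over $K$ and over $\overline K$ are equivalent.

Let $\lambda_m$ be the sum of the $m$th powers of the complex roots of
\[
X^q-N(X^{q-1}+\ldots+X)-1 .
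\]
With $\mu$ the M\"obius function, put
\[
\nu(n)=\frac1n\sum_{m\mid n}\mu(n/m)\lambda_m-\delta_{n,q}.
\]

\begin{cor}\label{cor:trdeg}
The algebra $\cZ$ has $\nu(n)$ polynomial generators of weight $n$, and these
can be chosen to be multiple zeta values. The field generated over $K$ by the
values of weight at most $n$ is purely transcendental of degree
$\nu(1)+\ldots+\nu(n)$. Moreover, $\cZ$ is a unique factorization domain in
which $\zeta(q-1)$ is prime.
\end{cor}
\begin{proof}
If there are $a_n$ generators of weight $n$, then $\prod_n(1-t^n)^{-a_n}$ is
the series in Theorem~\ref{thm:known}(b). Taking logarithms and applying
M\"obius inversion gives $a_n=\nu(n)$. The multiple zeta values span $\cZ_n$,
so some of them give a basis of the indecomposables of weight $n$. In a
positively graded polynomial algebra, any homogeneous lift of a basis of the
indecomposables is a set of polynomial generators. The remaining statements
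are immediate from Theorem~\ref{thm:poly}.
\end{proof}

For trivial $E$, the first values of $\nu(n)$ are as follows.
\[
\begin{array}{c|cccccccc}
n&1&2&3&4&5&6&7&8\\ \hline
q=2&1&0&1&1&2&2&4&5\\
q=3&1&1&1&2&4&5&10&15
\end{array}
\]

For example, let $q=2$. The generators of weight at most $6$ in
Theorem~\ref{thm:poly} are
\[
\zeta(1),\quad I[x^2y]=\zeta(2,1),\quad I[x^3y],\quad I[x^4y],\quad
I[x^3y^2],\quad I[x^5y],\quad I[x^2y,x^2y].
\]
The letter $x^4y^2$ is missing because $I[x^4y^2]=\zeta(2,1)^2$. To see the
reduction at work, note that $P_3=x^3+x^2y$ and $(xy^2)^+=c^{-1}P_3$. Hence
\[
\nabla(y^3)+\nabla(xy^2)=(1+c^{-1})P_3 .
\]
Applying $I$ gives $\zeta(1)^3=(1+c^{-1})\zeta(3)$, in agreement with
Carlitz's evaluation of these two values.

\part{$\cZ$: a coaction and values with odd indices}

\section{The Hopf algebra $\overline{\cZ}$}\label{sec:hopf}

We regard an index of a multiple zeta value as a word
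$\mathbf{s}=((\eps_1,s_1),\ldots,(\eps_r,s_r))$. The empty index has value
$1$. Let $\overline\zeta(\mathbf{s})$ be the class of $\zeta(\mathbf{s})$ in
$\overline{\cZ}=\cZ/\varpi\cZ$.

\begin{thm}\label{thm:hopf}
\begin{enumerate}
\item[(a)] There is a unique homomorphism of $K$-algebras
$\Delta\colon\cZ\lra\cZ\otimes\overline{\cZ}$ such that
\[
\Delta\zeta(\mathbf{s})=\sum_{\mathbf{s}=\mathbf{s}'\mathbf{s}''}
\zeta(\mathbf{s}')\otimes\overline\zeta(\mathbf{s}'')
\]
for all $\mathbf{s}$. It induces a connected graded Hopf algebra structure on
$\overline{\cZ}$, and it is a coaction of this Hopf algebra.
\item[(b)] The coalgebra $\overline{\cZ}$ is cofree. Its graded dual is the
free associative algebra on $\cA$, whose generators are counted
by~\eqref{eqn:g}.
\item[(c)] There is an isomorphism $\cZ\cong K[\varpi]\otimes\overline{\cZ}$
of graded $\overline{\cZ}$-comodule algebras.
\end{enumerate}
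\end{thm}
\begin{proof}
We identify $T(R_+)$ with $\cH/Y\cH$ and write $\overline\rho(u,T,v)$ for the
image of $\rho(u,T,v)$ in it. By Corollary~\ref{cor:gr}, we have
$\cZ=\cH/J$, and $\overline{\cZ}$ is the quotient of $T(R_+)$ by the span of
the $\overline\rho(u,T,v)$. Deconcatenation of words, together with
$Y\mapsto Y\otimes1$, defines an algebra homomorphism
$\delta\colon\cH\lra\cH\otimes T(R_+)$. We claim that
\begin{equation}\label{eqn:coideal}
\delta\rho(u,T,v)=\sum_{u=u'u''}u'\otimes\overline\rho(u'',T,v)
+\sum_{v=v'v''}\rho(u,T,v')\otimes v'' .
\end{equation}

Each of the three terms of $\rho(u,T,v)$ has one distinguished letter: it is
$\nabla T$, the letter multiplied by $T$, or the letter multiplied by $T^+$.
Cuts which send this letter to the right contribute to the first sum. Cuts
which send it to the left contribute to the second. If $u$ is empty, the
middle term is $T_\infty v$, and all its cuts contribute to the second sum.
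If $v$ is empty, the last term is zero.

The right hand side of~\eqref{eqn:coideal} has two further terms. One is the
middle term of $\overline\rho(u'',T,v)$ for empty $u''$, which vanishes
because $Y$ divides $T_\infty$. The other is the last term of $\rho(u,T,v')$
for empty $v'$, which vanishes by definition. This proves the claim.

It follows that $\delta$ descends to an algebra homomorphism $\Delta$, which
has the stated form by~\eqref{eqn:zeta}. It is unique because the
$\zeta(\mathbf{s})$ span $\cZ$. Since $\Delta\varpi=\varpi\otimes1$, it
descends further to $\overline{\cZ}$. Coassociativity and the counit are
inherited from deconcatenation, and a connected graded bialgebra is a Hopf
algebra. This proves (a).

By Theorem~\ref{thm:basis}, the words in $\cA$ give a basis of
$\overline{\cZ}$. The coproduct on this basis is deconcatenation, which
proves (b).

For (c), let $\alpha\colon\cZ\lra K[\varpi]$ be the $K[\varpi]$-algebra map
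which kills the generators $I(u^{p^k})$ of Theorem~\ref{thm:poly}. Then
\[
(\alpha\otimes\mathrm{id})\Delta\colon\cZ\lra K[\varpi]\otimes\overline{\cZ}
\]
is a $K[\varpi]$-linear map of graded comodule algebras. Modulo $\varpi$ it is
the identity of $\overline{\cZ}$. Both sides are free graded
$K[\varpi]$-modules, so it is an isomorphism.
\end{proof}

\begin{rem}
With Theorem~\ref{thm:hopf}(a) in hand, the argument of~\cite{BR} applies
word for word to $\overline{\cZ}\otimes\overline K$, with weight $n$ placed in
degree $2n$. By~\eqref{eqn:frob}, the $p$th power maps the basis of words
injectively to itself. Borel's theorem~\cite[Theorem~7.11]{MM} then leaves
only polynomial factors.

This also shows where the analogy with~\cite{Go} stops. In characteristic
zero the conjectural Hopf algebra is a shuffle algebra. Here $\overline{\cZ}$
has no nilpotents, so it is not a shuffle algebra, although its associated
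graded algebra is one.
\end{rem}

\section{Values with odd indices}\label{sec:odd}

The generators in Theorem~\ref{thm:poly} are explicit series, but in general
they are linear combinations of multiple zeta values.
Corollary~\ref{cor:trdeg} provides generators which are single values, without
naming them. We now name a large algebraically independent family of single
values.

Call a pair $(\eps,n)$ \emph{odd} unless $\eps=1$ and $(q-1)\mid n$. Put
$\varphi(\eps,n)=(\eps^p,pn)$. Choose any total order on the odd pairs with
$p\nmid n$, and extend it to all odd pairs as in Section~\ref{sec:poly}.

\begin{thm}\label{thm:odd}
The element $\zeta(q-1)$ and the multiple zeta values
\[
\zeta\bigl(\mathbf{s}^{p^k}\bigr),\qquad k\geq0,
\]
are algebraically independent over $\overline K$. Here $\mathbf{s}$ runs
through the Lyndon words in odd pairs which contain a pair $(\eps,n)$ with
$p\nmid n$.
\end{thm}
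\begin{proof}
By~\eqref{eqn:zeta} and Proposition~\ref{prop:lyndon}, it is enough to show
that the letters $e_\eps P_n$, for odd $(\eps,n)$, form a Frobenius alphabet.
The condition on $\varphi$ holds because $S_d(n)^p=S_d(pn)$.

The spaces $R_+$ and $\cT$ are graded by weight and by $E$, and $\nabla$
preserves both gradings. The letters $e_\eps P_n$ lie in different components,
so we only have to show that each is non-zero in $V$. Suppose that
$e_\eps P_n=\nabla T$, with $T$ in the component of $\cT$ indexed by
$(\eps,n)$. As this pair is odd, that component contains no power of $y$.
Hence $T_\infty=0$, and Lemma~\ref{lem:parts} gives
\[
\sum_{d\geq0}\eps^dS_d(n)=I[\nabla T]=0 .
\]
This is impossible: the term with $d=0$ is $1$, and all other terms lie in
$\theta^{-1}\F_q[[1/\theta]]$.
\end{proof}

Take $E$ to be trivial. The words of length one with $k=0$ give the
independence theorem of Chang and Yu~\cite{CY}. Next, suppose that
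$n_1,\ldots,n_r$ are not divisible by $q-1$ and have distinct prime-to-$p$
parts. We may choose the order so that $n_1,\ldots,n_r$ is increasing. Then
every word $(n_i,n_{i+1},\ldots,n_j)$ is Lyndon, and no two of these words are
related by a power of $\varphi$. So $\zeta(q-1)$ and the values
$\zeta(n_i,\ldots,n_j)$ are algebraically independent, which is Mishiba's
theorem~\cite{M1}. Theorem~\ref{thm:odd} also allows repeated indices and
indices whose ratio is a power of $p$.

\end{document}
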